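\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[Anisotropic parabolic equations with arbitrary growth]{Krylov--Safonov estimates for anisotropic fully nonlinear parabolic equations with no upper growth condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior H\"older estimate for bounded viscosity solutions of parabolic equations of anisotropic $(p_i)$-Laplacian type in nondivergence form with rough coefficients. It holds for every ellipticity ratio and all exponents $1<p_i<\infty$, so that slow and fast diffusion may coexist. More generally, the powers may be replaced by unrelated Young functions. A lower growth bound of order $p>1$ then suffices for a uniform modulus of continuity, with no doubling condition or other upper bound. A counterexample with $L\log L$ growth shows that the lower bound cannot be weakened to superlinearity. The proof is an induction on the number of variables and uses no barrier or covering lemma.
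\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the continuity of viscosity solutions of the parabolic inequalities
\begin{equation}\label{PDE}
\begin{cases}
u_t\ge \M^-_{\lambda,\Lambda}\Big(\big[|D_iu|^{\frac{p_i-2}2}\big]D^2u\big[|D_iu|^{\frac{p_i-2}2}\big]\Big)-\mu\Big(1+\sum_i|D_iu|^{p_i}\Big),\\[4pt]
u_t\le \M^+_{\lambda,\Lambda}\Big(\big[|D_iu|^{\frac{p_i-2}2}\big]D^2u\big[|D_iu|^{\frac{p_i-2}2}\big]\Big)+\mu\Big(1+\sum_i|D_iu|^{p_i}\Big).
\end{cases}
\end{equation}
Here $1<p_1\le\dots\le p_n<\infty$, $\mu\ge0$, $\M^\pm_{\lambda,\Lambda}$ are the Pucci operators, and $[a_i]=\operatorname{diag}(a_1,\dots,a_n)$. The two main examples are:
\begin{enumerate}
\item the anisotropic diffusion equation
\begin{equation}\label{model}
u_t=\sum_iD_i\big(|D_iu|^{p_i-2}D_iu\big);
\end{equation}
\item its version with rough coefficients $\lambda\Id\le(a_{ij})\le\Lambda\Id$ and a bounded source,
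\[
u_t=\sum_{i,j}a_{ij}(x,t)|D_iu|^{\frac{p_i-2}2}|D_ju|^{\frac{p_j-2}2}D_{ij}u+f(x,t).
\]
\end{enumerate}

When all $p_i=2$, solutions are H\"older continuous by the theory of Krylov and Safonov \cite{KS}. Arya and Julin \cite{AJ} extended this theory to parabolic equations with the isotropic degeneracy $|Du|^{p-2}$, $p>2$.

For different exponents, the usual methods require the $p_i$ to be close to each other. Let $\bar p$ be their harmonic mean. Ciani, Mosconi and Vespri \cite{CMV} obtained Harnack and H\"older estimates for \eqref{model} when $2<p_1\le p_n<\bar p(1+1/n)$. For general exponents, continuity is recorded as an open question in \cite{CGS}, even for bounded weak solutions of this model. In the stationary case with $p_i\ge2$, bounded solutions of the model are Lipschitz \cite{BB}, but the proof differentiates the equation. For rough coefficients in divergence form, a H\"older estimate under a small gap condition is given in \cite{DGV}.

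The closest work is that of Byun and Kim \cite{BK}, which builds on their study \cite{BK0} of equal exponents. For time-independent solutions, they prove a Harnack inequality when $p_1\ge2$ and
\begin{equation}\label{BKcond}
p_n\Big(n-\frac\lambda\Lambda\bar p\Big)<\Big(n-\frac\lambda\Lambda\Big)\bar p,
\end{equation}
and they deduce H\"older continuity. They also show that, for $\lambda=\Lambda$, the Harnack inequality is false whenever \eqref{BKcond} fails. The singular case $p_1<2$ is left open there.

Our first result is the parabolic H\"older estimate with no condition on the exponents. Let $Q_r=(-r,r)^n\times(-r,0)$.

\begin{thm}\label{main}
Let $1<p_1\le\dots\le p_n<\infty$ and $0<\lambda\le\Lambda$. Every bounded viscosity solution of \eqref{PDE} in $Q_1$ satisfies
\[
|u(x,t)-u(y,s)|\le C\big(|x-y|+|t-s|\big)^\alpha\qquad\text{for }(x,t),(y,s)\in Q_{1/2}.
\]
The exponent $\alpha>0$ depends only on $n,p_1,p_n,\lambda,\Lambda$. The constant $C$ depends also on $\mu$ and $\sup|u|$.
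\end{thm}

This follows from an estimate in which the upper growth plays no role at all. Split the space as $\R^n=\R^{n_1}\times\dots\times\R^{n_m}$ and let
\begin{equation}\label{F}
F(\xi)=\sum_{i=1}^mF_i(\xi_i),\qquad F_i(\xi_i)=G_i(|\xi_i|).
\end{equation}
We assume that $G_i\in C^1[0,\infty)\cap C^2(0,\infty)$, $G_i(0)=G_i'(0)=0$ and $G_i''>0$ on $(0,\infty)$. The only quantitative assumption is that, for some $p>1$,
\begin{equation}\label{lower}
sG_i'(s)\ge p\,G_i(s)\qquad\text{for all }s>0\text{ and all }i.
\end{equation}
Set $B[u]=D^2F(Du)^{1/2}D^2u\,D^2F(Du)^{1/2}$ and $H(\xi)=\xi\cdot DF(\xi)$, and consider
\begin{equation}\label{GPDE}
\M^-_{\lambda,\Lambda}(B[u])-\mu\big(1+H(Du)\big)\le u_t\le \M^+_{\lambda,\Lambda}(B[u])+\mu\big(1+H(Du)\big).
\end{equation}
The cylinders are now $Q_r=\Omega_r\times(-r,0)$, where $\Omega_r=\{x:|x_i|<r\text{ for all }i\}$. In the spirit of intrinsic scaling \cite{DGVbook}, we also use
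\[
\cQ(\omega,E)=\Big\{x:|x_i|<\frac{\omega}{G_i^{-1}(E)}\text{ for all }i\Big\}\times\Big(-\frac{\omega^2}E,0\Big).
\]

\begin{thm}\label{general}
There is $\theta_*\in(0,1)$, depending only on $n,p,\lambda,\Lambda$, with the following property. Let $\omega>0$ and $E\ge1$; if $\mu=0$, any $E>0$ is allowed. Put $\theta=\theta_*/\max\{1,\mu\omega\}$. For every viscosity solution of \eqref{GPDE} in $\cQ(\omega,E)$,
\begin{equation}\label{decay}
\osc_{\cQ(\omega,E)}u\le\omega\quad\Longrightarrow\quad\osc_{\cQ(\theta\omega,E)}u\le(1-\theta)\omega .
\end{equation}
Consequently, a bounded solution in $Q_1$ has a modulus of continuity in $Q_{1/2}$ that depends only on $F,\lambda,\Lambda,\mu$ and $\sup|u|$. If in addition $sG_i'(s)\le qG_i(s)$ for some $q<\infty$ and all $s$ and $i$, this modulus is H\"older, with an exponent depending only on $n,p,q,\lambda,\Lambda$.
\end{thm}

For instance, Theorem \ref{general} applies to $F(\xi)=|\xi_1|^{11/10}+|\xi_2|^{100}+e^{|\xi_3|^2}-1$. With $m=1$ it covers isotropic equations of $p$-Laplacian or Orlicz type.

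\begin{cor}\label{liouville}
If $\mu=0$, every bounded viscosity solution of \eqref{GPDE} in $\R^n\times(-\infty,0)$ is constant.
\end{cor}

\begin{rmk}
Viscosity solutions are continuous by definition, and the theorems quantify this continuity. If $F\in C^2$, for example if $p_1\ge2$ in \eqref{PDE}, they apply to viscosity solutions in the usual sense. Definition \ref{visc} also handles singular equations, and by Lemma \ref{usual} it includes locally uniform limits of solutions of the standard regularizations. We do not discuss the identification with weak solutions of \eqref{model}.
\end{rmk}

The remaining hypothesis \eqref{lower} cannot be replaced by superlinear growth, even for stationary isotropic equations.

\begin{thm}\label{sharp}
Let $n=4$ and $F(\xi)=|\xi|\log(1+|\xi|)$. There are $\Lambda>1$ and smooth functions $u_k$, $k\ge8$, in the unit ball such that
\[
\M^-_{1,\Lambda}(B[u_k])\le0\le\M^+_{1,\Lambda}(B[u_k]),\qquad |u_k|\le1,\qquad \osc_{\{|x|=e^{-k/2}\}}u_k\ge1 .
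\]
\end{thm}

\subsection{Discussion of the growth condition}
Continuity and the Harnack inequality are thus governed by different features of the equation. The Harnack inequality is sensitive to the spread of the exponents, while continuity needs only that no direction be too close to linear growth. Since the counterexamples of \cite{BK} are stationary solutions of \eqref{PDE}, there is no pointwise intrinsic Harnack inequality in our generality. What survives is a weak Harnack inequality in measure, Theorem \ref{weak}. We do not claim a power rate of decay in that theorem, and none is needed.

\subsection{Outline of the proof}
We slide paraboloids from below, as Cabr\'e \cite{Ca} and Savin \cite{Sa} do. For powers, our paraboloids are those of \cite{BK0,BK}, from which we also take the use of coordinate slices. The idea of comparing contact sets of different openings globally, without a covering lemma, is due to Mooney \cite{Mo}; see \cite{Se} for uniformly parabolic equations.

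The difficulty is to keep each contact point at a bounded distance from the vertex as the opening grows. In \cite{Mo} the contact points are confined by a radial barrier, and in \cite{BK} it is the construction of a barrier that requires \eqref{BKcond}. We argue by induction instead. Minimizing a supersolution over one variable, with a penalty, gives a supersolution in the other variables. By the inductive hypothesis, from most vertices one can then reach a point where $u$ is bounded by moving only the variable $x_i$. This confines the contact point in the direction $x_i$, for every opening. The argument compares $G_i$ only with itself, so no relation among the $G_i$ is needed. Minimizing over time gives, in a similar way, control of $u_t$ at the contact points of most vertices.

Section \ref{s2} contains the preliminaries and Section \ref{s3} the measure estimates. The induction is carried out in Section \ref{s4}. Theorems \ref{main} and \ref{general} are proved in Section \ref{s5}, and Theorem \ref{sharp} in Section \ref{s6}.

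\section{Notation and Preliminaries}\label{s2}

We write $x=(x_1,\dots,x_m)$ with $x_i\in\R^{n_i}$, and $D_i$ is the gradient in $x_i$. For $I\subset\{1,\dots,m\}$, the subscript $I$ refers to the variables $(x_i)_{i\in I}$. Thus $F_I=\sum_{i\in I}F_i$, and $B_I[u]$ is formed from $F_I$, $D_Iu$ and $D_I^2u$. Let $p'=p/(p-1)$. Until Section \ref{s6}, all constants may depend on $n,p,\lambda,\Lambda$ without mention.

For a symmetric matrix $X$ with eigenvalues $e_j$,
\[
\M^-(X)=\lambda\sum_{e_j>0}e_j+\Lambda\sum_{e_j<0}e_j,\qquad \M^+(X)=-\M^-(-X).
\]
The operator $\M^-$ is monotone and superadditive. For these facts, and for inf-convolutions, see \cite{CC}.

Let $*$ denote the Legendre transform. The paraboloids of opening $K>0$ are
\[
P_{i,K}(z)=\frac1KG_i^*(K|z|),\qquad P_K(x)=\sum_iP_{i,K}(x_i)=\frac1KF^*(Kx).
\]
Each $P_{i,K}$ is strictly convex and $C^1$, and it is $C^2$ away from $0$. The gradient $\xi_i$ of $-P_{i,K}(x_i-y_i)$ satisfies $DF_i(\xi_i)=K(y_i-x_i)$. For $x_i\ne y_i$ its Hessian is $-K\,D^2F_i(\xi_i)^{-1}$, so its matrix $B$ equals $-K\Id$. We give $B$ the same value at $x_i=y_i$.

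\begin{defn}\label{visc}
A \emph{test function} at $(\bar x,\bar t)$ has the form
\[
\phi(x,t)=\psi(x_I,t)-\sum_{j\notin I}P_{j,K_j}(x_j-\bar x_j),
\]
where $K_j>0$, $\psi$ is $C^2$ near $(\bar x_I,\bar t)$, and $D_i\psi(\bar x_I,\bar t)\ne0$ for $i\in I$. At $(\bar x,\bar t)$, the matrix $B[\phi]$ is block diagonal with blocks $B_I[\psi]$ and $-K_j\Id$, $j\notin I$.

A continuous function $u$ is a \emph{supersolution} of \eqref{GPDE} if $\phi$ satisfies the first inequality at $(\bar x,\bar t)$ whenever $\phi$ is a test function there and $u-\phi$ has a local minimum there. It is a \emph{viscosity solution} if $u$ and $-u$ are supersolutions.
\end{defn}

Inequalities \eqref{PDE} are understood in the same way, with $n_i=1$ and $G_i(s)=s^{p_i}/(p_i(p_i-1))$.

\begin{lem}\label{usual}
Let $F^k\in C^2(\R^n)$ be convex and of the form \eqref{F}, with $G_i^k\to G_i$ in $C^1_{\rm loc}[0,\infty)\cap C^2_{\rm loc}(0,\infty)$. Let $u^k$ be continuous viscosity supersolutions for $F^k$ in the usual sense, and let $u^k\to u$ locally uniformly. Then $u$ is a supersolution in the sense of Definition \ref{visc}. In particular, if $F\in C^2$, this holds for every usual supersolution.
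\end{lem}

\begin{proof}
Let $u-\phi$ have a local minimum at $(\bar x,\bar t)$. We make it strict by subtracting $|x_I-\bar x_I|^4+|t-\bar t|^2$ from $\psi$ and increasing each $K_j$ by an arbitrarily small amount. Form $\phi^k$ by replacing $P_{j,K_j}$ with
\[
P_j^k(z)=K_j^{-1}\big(F_j^k+\tfrac1{2k}|\cdot|^2\big)^*(K_jz).
\]
Then $\phi^k\in C^2$ and $\phi^k\to\phi$ in $C^1$ near $(\bar x,\bar t)$. Since $D^2P_j^k=K_j(D^2F_j^k(DP_j^k)+k^{-1}\Id)^{-1}$, the $j$-th block of $B[\phi^k]$, computed with $F^k$, is at least $-K_j\Id$. The functions $u^k-\phi^k$ have local minima at points converging to $(\bar x,\bar t)$. We write the inequality at these points, use the monotonicity of $\M^-$, and pass to the limit.
\end{proof}

By \eqref{lower}, $\xi_i\cdot DF_i(\xi_i)\le p'F_i^*(DF_i(\xi_i))$. This gives a rule that we use repeatedly.
\begin{itemize}
\item[(T)] If $\phi$ is a test function in the variables other than $x_i$, then $\phi-P_{i,K}(x_i-y_i)$ is a test function at any value of $x_i$. The matrix $B$ gains the block $-K\Id$, and $H$ increases by at most $p'KP_{i,K}(x_i-y_i)$.
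\end{itemize}

\begin{rmk}[Scaling]\label{scal}
Given $h,E>0$, put $r_i=h/G_i^{-1}(E)$ and
\[
v(x,t)=\frac1hu\Big(r_1x_1,\dots,r_mx_m,\frac{h^2t}E\Big),\qquad\tilde G_i(s)=\frac1EG_i\Big(\frac{hs}{r_i}\Big).
\]
The functions $\tilde G_i$ satisfy \eqref{lower} and $\tilde G_i(1)=1$. Paraboloids of opening $K$ become paraboloids of opening $Kh/E$. If $u$ is a supersolution, then
\[
v_t\ge\M^-(\tilde B[v])-\mu h/E-\mu h\tilde H(Dv).
\]
\end{rmk}

From now until the end of Section \ref{s4}, we assume that $G_i(1)=1$. Then $G_i(s)\ge s^p$ for $s\ge1$, and so $s-1\le G_i^*(s)\le s+s^{p'}$. Hence
\begin{equation}\label{Pbound}
|z|-1\le P_{i,K}(z)\le|z|+K^{p'-1}|z|^{p'}\qquad\text{for }K\ge1 .
\end{equation}
For $R>2$ and $c\ge1$, let $\cS(R,c)$ be the class of nonnegative $u\in C(Q_R)$ such that
\begin{equation}\label{class}
u_t\ge\M^-(B[u])-c-H(Du)/R\qquad\text{in }\{u<R\},
\end{equation}
in the sense of Definition \ref{visc}. By restriction, $\cS(R,c)\subset\cS(R',c)$ for $R'\le R$. We allow $m=0$, in which case \eqref{class} reads $u_t\ge-c$. Put $C_0=\Lambda n+c+p'$ and
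\[
u_K(y,t)=\min_{x\in\overline\Omega_{R-1}}\big\{u(x,t)+P_K(x-y)\big\}\qquad(y\in\Omega_1,\ K\ge1).
\]

\begin{lem}\label{time}
Let $J$ be an open interval. Let $u\ge0$ be continuous on $\overline\Omega_{R-1}\times J$ and satisfy \eqref{class} in the interior. For $y\in\Omega_1$ and $K\ge1$, the function $t\mapsto u_K(y,t)+C_0Kt$ is nondecreasing on every interval where $u_K(y,\cdot)<R-3$. Consequently, for $s<t$ in $J$,
\begin{equation}\label{back}
u_K(y,s)\le u_K(y,t)+C_0K(t-s),
\end{equation}
provided that the right side is less than $R-3$.
\end{lem}

\begin{proof}
Suppose that a smooth $\psi$ touches $u_K(y,\cdot)$ from below at a time $t$ with $u_K(y,t)<R-3$, and let $x$ be a minimizer. By \eqref{Pbound}, $x\in\Omega_{R-1}$. Moreover $u(x,t)<R$ and $P_K(x-y)<R$. The function $\psi-P_K(\cdot-y)$ touches $u$ from below at $(x,t)$, so (T) gives
\[
\psi'(t)\ge-\Lambda nK-c-p'K\ge-C_0K .
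\]
This proves the monotonicity. Inequality \eqref{back} follows by continuity, going backward from $t$.
\end{proof}

\section{Basic measure estimates}\label{s3}

The aim of this section is the following proposition. It converts information along coordinate subspaces into information in measure.

\begin{prop}\label{key}
Given $\eta\in(0,1)$ and $N,c\ge1$, there are $K_*,M,R_*\ge1$ with the following property. Let $R\ge R_*$ and $u\in\cS(R,c)$. Let $J$ be an open interval of length one with $\overline J\subset(-R,0)$. Let $V\subset\Omega_1\times J$ be measurable, and assume that for every $(y,t)\in V$:
\begin{enumerate}
\item[(a)] for each $i$ there is a point $z$ with $z_j=y_j$ for $j\ne i$, $|z_i-y_i|\le N$ and $u(z,t)\le N$;
\item[(b)] $u_K(y,s)\le NK$ for all $s\in J$ and $K\in[1,K_*]$.
\end{enumerate}
Then
\[
|\{u\le M\}\cap(\Omega_1\times J)|\ge|V|-\eta .
\]
If $u$ is independent of $t$, assumption {\rm(b)} may be omitted.
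\end{prop}

Put $d=2N+1$ and $M_K=2N+N^{p'}K^{p'-1}$. The number $K_*$ will be chosen below in terms of $\eta,N,c$. We then take $M=M_{K_*}+1$ and
\begin{equation}\label{Rstar}
R_*=4+M+NK_*+n\big(d+K_*^{p'-1}d^{p'}\big).
\end{equation}

We may assume that $u$ is semiconcave in $(x,t)$ near $\overline\Omega_{R-1}\times\overline J$. Indeed, the inf-convolutions of $u$ over a slightly larger compact cylinder are semiconcave, lie between $0$ and $u$, and converge uniformly to $u$. They satisfy \eqref{class} near $\overline\Omega_{R-1}\times\overline J$, because the test functions and the inequality are translation invariant. They also inherit (a), (b) and independence of $t$. It therefore suffices to prove the conclusion for them, with $M-1$ in place of $M$.

For $1\le K\le K_*$, let $S_K$ be the set of points $(x,t)\in\overline\Omega_{d+1}\times J$ such that $u(x,t)\le M_K$ and
\[
x\text{ minimizes }u(\cdot,t)+P_K(\cdot-y)\text{ over }\overline\Omega_{R-1}\text{ for some }y\text{ with }\max_i|y_i-x_i|\le d .
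\]
This set is relatively closed in $\R^n\times J$. At its points $u(\cdot,t)$ is differentiable, being semiconcave and touched from below by a $C^1$ function. The vertex $y$ is therefore unique, and $(y,t)=Y_K(x,t)$, where
\[
Y_L(x,t)=\Big(x+\frac1LDF(Du(x,t)),\,t\Big).
\]
By uniqueness and compactness, the vertex is continuous on $S_K$. Hence so is $Du$.

\begin{lem}\label{nested}
Let $L>K$. Then $Y_L$ is injective on $S_K$, and it moves each $x_i$ by at most $dK/L$. If $L\le K_*$, then $S_K\subset S_L$.
\end{lem}

\begin{proof}
Fix $(x,t)\in S_K$ and put $X=DF(Du(x,t))$, so that $|X_i|\le dK$. The point $x$ minimizes $u(\cdot,t)+P_L(\cdot-x-X/L)$ exactly when $u(\cdot,t)\ge q_L$, where
\[
q_L(z)=u(x,t)-\frac{F^*(X-L(z-x))-F^*(X)}L .
\]
By the strict convexity of $F^*$, we have $q_L(z)<q_K(z)\le u(z,t)$ for $z\ne x$. Thus $x$ is the unique minimizer for the vertex $x+X/L$, and all the claims follow.
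\end{proof}

By Alexandrov's theorem, $u$ is twice differentiable almost everywhere. At such a point of $S_K$, put $I=\{i:D_iu\ne0\}$ and $B=B_I[u]$. If $I=\emptyset$, traces are $0$ and determinants are $1$.

\begin{lem}\label{area}
Almost everywhere in $S_K$,
\begin{equation}\label{pointwise}
B\ge-K\Id,\qquad\lambda\tr(B+K\Id)\le u_t+C_0K .
\end{equation}
For every Borel set $A\subset S_K$ and every $L\ge K$,
\begin{equation}\label{areaf}
|Y_L(A)|\le\int_A\det(\Id+B/L)\,dx\,dt,
\end{equation}
with equality if $L>K$.
\end{lem}

\begin{proof}
Let $S^I$ be the part of $S_K$ where $\{i:D_iu\ne0\}=I$. On $S^I$, the vertex satisfies $y_i\ne x_i$ for $i\in I$ and $y_j=x_j$ for $j\notin I$. The touching paraboloid is $C^2$ in $x_I$ near the contact point, which gives $B\ge-K\Id$.

To obtain the second inequality, fix the values $x_j=a_j$ for $j\notin I$, and set
\[
w(x_I,t)=\min_{|z_j|\le R-1,\ j\notin I}\Big\{u(x_I,z,t)+\sum_{j\notin I}P_{j,K}(z_j-a_j)\Big\}.
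\]
This function is semiconcave, and it equals $u(\cdot,a,\cdot)$ on the corresponding slice of $S^I$. Almost every point of the slice is a density point at which both functions are twice differentiable. At such a point their second order Taylor polynomials in $(x_I,t)$ agree. Let $\psi$ be this polynomial minus $\varepsilon$ times the squared distance to the point. Then $\psi-\sum_{j\notin I}P_{j,K}(x_j-a_j)$ is a test function touching $u$ from below.

By \eqref{Pbound} and \eqref{Rstar}, we have $u<R$ and $H(Du)\le p'KP_K(x-y)\le p'KR$ on $S_K$. Applying \eqref{class} and letting $\varepsilon\to0$, we get
\[
u_t\ge\M^-\big(B\oplus(-K\Id)\big)-c-p'K\ge\lambda\tr(B+K\Id)-C_0K .
\]
By Fubini's theorem, this holds almost everywhere in $S^I$.

For \eqref{areaf}, note that on $S^I$ the map $Y_L$ leaves $t$ and the $x_j$, $j\notin I$, unchanged. Fix these variables, and let $\Sigma$ be the resulting slice of $S^I$. Near any point of $\Sigma$, the distances $|x_i-y_i|$, $i\in I$, stay away from zero. The touching paraboloids and the semiconcavity then give
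\[
|u(z_I)-u(x_I)-D_Iu(x_I)\cdot(z_I-x_I)|\le C|z_I-x_I|^2
\]
for all $x_I\in\Sigma$ and all $z_I$ in a neighborhood of that point, with $C$ depending on $u$ and on the neighborhood. Hence $D_Iu$, and with it $Y_L$, is locally Lipschitz on $\Sigma$. Almost everywhere on almost every slice, the Jacobian of $Y_L$ is
\[
\det\big(\Id+L^{-1}D^2F_I(D_Iu)D_I^2u\big)=\det(\Id+B/L)\ge0 .
\]
The set $Y_L(A\cap S^I)$ is measurable, as a continuous image of a Borel set. The area formula and Fubini's theorem give \eqref{areaf} for $A\cap S^I$, and we sum over $I$. If $L>K$, injectivity gives equality.
\end{proof}

The second estimate of the next lemma says that $Y_L$ barely increases the volume of subsets of $S_K$ when $L$ is much larger than $K$.

\begin{lem}\label{two}
Let $A\subset S_K$ be a Borel set.
\begin{enumerate}
\item If $\Theta>0$ and $u_t\le\Theta K$ on $A$, then $|Y_K(A)|\le C_1|A|$, where $C_1=(1+(\Theta+C_0)/\lambda)^n$.
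\item If $0<\delta<1$, then $|Y_{K/\delta}(A)|\le|A|+2^n\delta|\Omega_{2d+1}|$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{pointwise} and \eqref{areaf}. For (2), let $Kb_j$ be the eigenvalues of $B$. Since $b_j\ge-1$, we have $1+b_j^+\le2(1+b_j/2)$, and so
\[
\prod_j(1+\delta b_j)\le1+\delta\prod_j(1+b_j^+)\le1+2^n\delta\prod_j(1+b_j/2).
\]
We integrate over $A$ and use \eqref{areaf}, with equality for $L=2K$. This gives $|Y_{K/\delta}(A)|\le|A|+2^n\delta|Y_{2K}(A)|$. Finally, $Y_{2K}(A)\subset\Omega_{2d+1}\times J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose $\Theta>0$, then $\delta\in(0,1)$, and then an integer $k\ge1$, so that each of the three numbers
\[
\frac{(N+C_0)|\Omega_1|}\Theta,\qquad|\Omega_{1+\delta d}\setminus\Omega_1|+2^n\delta|\Omega_{2d+1}|,\qquad\frac{C_1|\Omega_{d+1}|}k
\]
is at most $\eta/3$. Put $K_*=\delta^{-k}$. The sets $S_{\delta^{-l}}$, $0\le l\le k$, increase with $l$ and lie in $\overline\Omega_{d+1}\times J$. Hence there are $K\ge1$ and $L=K/\delta\le K_*$ such that
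\begin{equation}\label{pigeon}
C_1|S_L\setminus S_K|\le\eta/3 .
\end{equation}

\emph{Step 1: confinement.} Let $(y,t)\in V$, and let $x$ be a minimizer in the definition of $u_L(y,t)$. For each $i$, assumption (a) gives
\[
u(x,t)+P_{i,L}(x_i-y_i)\le u_L(y,t)\le N+P_{i,L}(N).
\]
In particular $u(x,t)\le M_L$. Suppose that $r=|x_i-y_i|>N$. Since $G_i^*$ is convex and vanishes at $0$, it is superadditive. Thus
\[
r-N-1\le P_{i,L}(r-N)\le P_{i,L}(r)-P_{i,L}(N)\le N,
\]
that is, $r\le d$. Therefore $(x,t)\in S_L$ and $Y_L(x,t)=(y,t)$.

\emph{Step 2: the time derivative.} Let $y$ be in the projection of $V$. By (b) and Lemma \ref{time}, the function $s\mapsto u_L(y,s)+C_0Ls$ is nondecreasing on $J$, with total increase at most $(N+C_0)L$. Hence $\partial_tu_L(y,t)$ exists and is at most $\Theta L$, except on a set of times of measure at most $(N+C_0)/\Theta$. Removing the exceptional points leaves a set $V'\subset V$ with $|V'|\ge|V|-\eta/3$. If $u$ is independent of $t$, we simply take $V'=V$.

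Let $(y,t)\in V'$, with contact point $x$. The semiconcave function $u(x,\cdot)$ is touched from below at $t$ by $u_L(y,\cdot)-P_L(x-y)$. Thus $u_t(x,t)$ exists and is at most $\Theta L$.

\emph{Step 3: counting the vertices.} By Lemma \ref{two}(1) and \eqref{pigeon}, the points of $V'$ with a contact point in $S_L\setminus S_K$ have measure at most $\eta/3$. Every other point of $V'$ has a contact point in $S_K$, and by Lemma \ref{nested} this contact point lies in $\Omega_{1+\delta d}\times J$. By Lemma \ref{two}(2), these other points have measure at most
\[
|S_K\cap(\Omega_{1+\delta d}\times J)|+2^n\delta|\Omega_{2d+1}|\le|S_K\cap(\Omega_1\times J)|+\eta/3 .
\]
Altogether $|V|\le|S_K\cap(\Omega_1\times J)|+\eta$. Since $u\le M-1$ on $S_K$, the proof is complete.
\end{proof}

\section{Weak Harnack inequality in measure}\label{s4}

We first show that any one variable can be eliminated. Let $\hat x_i$ denote $x$ with the component $x_i$ removed.

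\begin{lem}\label{marg}
Let $R>4$ and $u\in\cS(R,c)$.
\begin{enumerate}
\item For each $i$, the function
\[
u^i(\hat x_i,t)=\min_{|x_i|\le R-1}\{u(x,t)+P_{i,1}(x_i)\}
\]
belongs to $\cS(R-2,C_0)$ for the integrand $\sum_{j\ne i}F_j$.
\item For each $\tau\in(0,1)$, the time-independent function
\[
u^0(x)=\min_{1-R\le t<0}\{u(x,t)+|t|+\tau/|t|\}
\]
belongs to $\cS(R-2,c+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Locally, both minima may be taken over a fixed compact set, so both functions are continuous. Where a minimum is less than $R-2$, it is attained at an interior point at which $u<R$. For (1), this uses \eqref{Pbound}.

If a test function $\phi$ touches $u^i$ from below at such a point, then $\phi-P_{i,1}$ touches $u$ from below at the minimizer, where $P_{i,1}<R$. Now (1) follows from (T).

If $\phi$ touches $u^0$ from below at such a point $(\bar x,\bar t)$, then $\phi_t=0$ there. The function $\phi(x,\bar t)-|t|-\tau/|t|$ touches $u$ from below at the minimizer, and its time derivative is $1-\tau/t^2\le1$. This gives (2).
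\end{proof}

Let $W_T=\Omega_1\times(-T-1,-T)$.

\begin{thm}\label{weak}
Given $\eta\in(0,1)$ and $c,a\ge1$, there is $T_0\ge1$ with the following property. For every $T\ge T_0$ there are $M$ and $R>T+1$ such that
\[
u\in\cS(R,c),\quad\inf_{Q_1}u<a\qquad\Longrightarrow\qquad|\{u>M\}\cap W_T|\le\eta .
\]
The constants are the same for all $G_i$ satisfying \eqref{lower} and $G_i(1)=1$.
\end{thm}

\begin{proof}
We use induction on $m$. If $m=0$, then $u_t\ge-c$ in $\{u<R\}$. Hence $u\le M:=a+c(T+1)$ on $(-T-1,-T)$, provided that $T\ge1$ and $R>M$.

Let $m\ge1$, and assume the theorem for $m-1$. Below, $R$ is chosen last and is large enough for each result that we apply. No other constant depends on it.

\emph{Step 1: the space variables.} By \eqref{Pbound}, the infimum of $u^i$ over its unit cylinder is less than $a+2$. We apply the inductive hypothesis to each $u^i$, with the parameters $\eta/(4n2^n)$, $C_0$ and $a+2$. This gives $T_1$, and for each $T\ge T_1$ a number $M_1$, such that
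\[
V_1=\{(y,t)\in W_T:u^i(\hat y_i,t)\le M_1\text{ for all }i\}\quad\text{satisfies}\quad|W_T\setminus V_1|\le\eta/4 .
\]
For $(y,t)\in V_1$, a minimizer $z_i$ in the definition of $u^i(\hat y_i,t)$ has $|z_i|\le M_1+1$. Thus assumption (a) of Proposition \ref{key} holds on $V_1$ for every $N\ge M_1+2$.

\emph{Step 2: time-independent functions.} If $u$ does not depend on $t$, we take $T=T_1$ and apply Proposition \ref{key} to $V_1$, with $\eta/2$. This gives
\begin{equation}\label{stat}
|\{u>M\}\cap\Omega_1|\le\eta,
\end{equation}
with $M$ and $R$ depending on $\eta,c,a$. So \eqref{stat} is now available for this $m$ and all values of these parameters.

\emph{Step 3: the time variable.} For general $u$, choose $(x_0,t_0)\in Q_1$ with $u(x_0,t_0)<a$, and form $u^0$ with $\tau=|t_0|$. Then $u^0(x_0)<a+2$. By Lemma \ref{marg}(2) and \eqref{stat}, there is $M_2$, independent of $T$ and $\tau$, such that
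\[
|\{u^0>M_2\}\cap\Omega_1|\le\eta/4 .
\]
Put $T_0=\max\{T_1,M_2\}$. For $T\ge T_0$, let
\[
V=\{(y,t)\in V_1:u^0(y)\le M_2\},\qquad N=M_1+M_2+2+C_0(T+1).
\]
Then $|W_T\setminus V|\le\eta/2$. Let $K_*,M,R_*$ be given by Proposition \ref{key} for $\eta/2$, $N$ and $c$.

If $(y,t)\in V$, there is $t_y\in[-M_2,0)$ with $u(y,t_y)\le M_2$. Hence $u_K(y,t_y)\le M_2$ for all $K$. Since $t_y\ge-T$ and $R\ge R_*>NK_*+3$, inequality \eqref{back} gives
\[
u_K(y,s)\le M_2+C_0K(T+1)\le NK\qquad\text{for }-T-1<s<-T,\quad1\le K\le K_* .
\]
This is assumption (b). Proposition \ref{key} now yields $|\{u>M\}\cap W_T|\le\eta$.
\end{proof}

\section{H\"older continuity}\label{s5}

\begin{proof}[Proof of Theorem \ref{general}]
We apply Theorem \ref{weak} with $c=a=1$, $\eta=\frac13\min\{1,|\Omega_1|\}$ and $T=T_0$. We enlarge $R$ so that $R>2M$, and put $\theta_*=1/R$. There are finitely many splittings of $\R^n$, so one $\theta_*$ serves for all of them.

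Let $v$ be the rescaling of $u-\inf_{\cQ(\omega,E)}u$ given by Remark \ref{scal}, with $h=\theta\omega$. The cylinder $\cQ(\theta\omega,E)$ becomes $Q_1$, the image of $\cQ(\omega,E)$ contains $Q_R$, and $0\le v\le1/\theta$. Since $\mu h\le1/R$ and $\mu h/E\le1$, both $v$ and $1/\theta-v$ belong to $\cS(R,1)$.

Suppose that $\osc_{Q_1}v>1/\theta-1$. Then both functions have infimum less than $1$ in $Q_1$. By Theorem \ref{weak}, each exceeds $M$ on at most a third of $W_T$. So at some point both are at most $M$, and $1/\theta\le2M<R$. This contradicts $\theta\le1/R$ and proves \eqref{decay}.

Now let $u$ be a bounded solution in $Q_1$, and put $\omega_0=2\sup|u|+1$. Choose $E_0\ge1$ so that $\cQ(\omega_0,E_0)\subset Q_{1/2}$, and define
\[
\theta_k=\frac{\theta_*}{\max\{1,\mu\omega_k\}},\qquad\omega_{k+1}=(1-\theta_k)\omega_k,\qquad E_{k+1}=\max_iG_i\big(\theta_k^{-2}G_i^{-1}(E_k)\big).
\]
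Then $G_i^{-1}(E_{k+1})\ge\theta_k^{-2}G_i^{-1}(E_k)$, and $E_{k+1}\ge\theta_k^{-2}E_k$ by convexity. Hence $\cQ(\omega_{k+1},E_{k+1})\subset\cQ(\theta_k\omega_k,E_k)$. Iterating \eqref{decay}, we obtain
\[
\osc_{(x,t)+\cQ(\omega_k,E_k)}u\le\omega_k\qquad\text{for all }(x,t)\in Q_{1/2}\text{ and }k\ge0 .
\]
The sequence $\theta_k$ is nondecreasing, so $\omega_k\to0$ geometrically, and $\theta_k=\theta_*$ after a controlled number of steps. Given two points, we center the cylinders at the later one. This gives the modulus of continuity.

If $sG_i'\le qG_i$, then $E_{k+1}\le\theta_k^{-2q}E_k$, and by concavity $G_i^{-1}(E_{k+1})\le\theta_k^{-2q}G_i^{-1}(E_k)$. Once $\theta_k=\theta_*$, each step multiplies the sides of the cylinder by at least $(1-\theta_*)^2\theta_*^{2q}$ and multiplies $\omega_k$ by $1-\theta_*$. The modulus is therefore H\"older, with an exponent depending only on $\theta_*$ and $q$.
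\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n_i=1$ and $G_i(s)=s^{p_i}/(p_i(p_i-1))$. Then $D^2F(\xi)=[|\xi_i|^{p_i-2}]$ and $\sum_i|\xi_i|^{p_i}\le p_nH(\xi)$. Theorem \ref{general} applies with $p=p_1$, $q=p_n$, and $p_n\mu$ in place of $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
Suppose that the total oscillation $\omega$ of $u$ is positive. As $E\to0$, the cylinders $\cQ(\theta_*\omega,E)$ exhaust $\R^n\times(-\infty,0)$. Then \eqref{decay} gives $\omega\le(1-\theta_*)\omega$, which is impossible.
\end{proof}

\section{Sharpness of the lower growth condition}\label{s6}

For nearly linear growth, $B[u]$ gives little weight to the second derivative in the direction of $Du$. We use this to extend a function homogeneous of degree zero from a cone to the whole ball, keeping its level sets uniformly saddle-shaped.

\begin{proof}[Proof of Theorem \ref{sharp}]
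\emph{Construction.} Write $x=(y,z)\in\R^2\times\R^2$, and put
\[
\sigma=\frac{|y|^2-|z|^2}{|x|^2}\in[-1,1],\qquad\tau=-\log|x|^2>0 .
\]
Fix a smooth odd function $\chi$ with $0\le\chi'\le\frac14$, $\chi=0$ on $[-\frac12,\frac12]$ and $\kappa:=\chi(1)>0$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $k\ge8$, let
\[
\beta(\sigma,\tau)=\zeta(\tau-k)(\sigma-\chi(\sigma)),\qquad b(\sigma,\tau)=\sigma-\beta(\sigma,\tau).
\]
Then $|\beta|\le1-\kappa$ for $|\sigma|\le1$, $b(0,\tau)=0$ and $0\le b_\sigma\le1$. Moreover $b=\chi(\sigma)$ for $\tau\le k$, and $b=\sigma$ for $\tau\ge k+1$. Let $U$ solve
\[
U_\tau+bU_\sigma=0,\qquad U(\sigma,0)=\sigma,
\]
and set $u(x)=u_k(x)=U(\sigma,\tau)$. Below, $C$ does not depend on $k$.

Along the characteristics $\dot\sigma=b$, the quantity $|\sigma|$ is nondecreasing, so $|u|\le1$. For $|\sigma|\le\frac12$ and $\tau\le k$ we have $u=\sigma$, which gives the claimed oscillation. For $\tau\ge k+1$ we have $u=U(e^{k+1}(|y|^2-|z|^2),k+1)$, so $u$ is smooth at the origin.

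\emph{Estimates for $U$.} Along a characteristic, put $\rho(\tau)=\exp\int_0^\tau b_\sigma$. This is the derivative of the flow with respect to its initial value. Thus
\[
U_\sigma=\frac1{\rho(\tau)},\qquad\frac{U_{\sigma\sigma}}{U_\sigma}=-\int_0^\tau b_{\sigma\sigma}\frac{\rho(s)}{\rho(\tau)}\,ds .
\]
The function $\rho$ is nondecreasing, and $\rho(\tau)\le e^{\tau/4+(\tau-k)^+}$. For $\tau\ge k+1$ we have $b_\sigma=1$ and $b_{\sigma\sigma}=0$. Hence $\Gamma=|U_{\sigma\sigma}|/U_\sigma$ satisfies
\begin{equation}\label{Gamma}
\Gamma\le C\tau\quad\text{for all }\tau,\qquad\Gamma\le Cke^{k-\tau}\quad\text{for }\tau\ge k+1 .
\end{equation}

\emph{Derivatives of $u$.} For $x\ne0$, the equation for $U$ gives
\[
Du=wZ,\qquad w=\frac{2U_\sigma}{|x|^2},\qquad Z=\big((1-\beta)y,\,-(1+\beta)z\big).
\]
Here $\kappa|x|\le|Z|\le2|x|$ and $|DZ|\le C$. Since $\partial_\tau\log U_\sigma=-b_\sigma-b\,\partial_\sigma\log U_\sigma$, we also have $|x||D\log w|\le C(1+\Gamma)$. Let $\nu=Z/|Z|$. The matrix $D^2u=w(DZ+Z\otimes D\log w)$ is symmetric, and so
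\begin{equation}\label{hess}
|D^2u\,e|\le Cw\quad\text{for unit vectors }e\perp\nu,\qquad|u_{\nu\nu}|\le Cw(1+\Gamma).
\end{equation}
Choose unit vectors $e\in\R^2\times\{0\}$ and $e'\in\{0\}\times\R^2$ orthogonal to $x$. Both are orthogonal to $\nu$, and
\begin{equation}\label{saddle}
u_{ee}=w(1-\beta)\ge\kappa w,\qquad u_{e'e'}=-w(1+\beta)\le-\kappa w .
\end{equation}

\emph{The inequalities.} With $G(s)=s\log(1+s)$ and $s=|Du|$,
\[
D^2F(Du)=\frac{G'(s)}s\big(\Id-\nu\otimes\nu+\varepsilon\,\nu\otimes\nu\big),\qquad\varepsilon=\frac{sG''(s)}{G'(s)}\le\min\Big\{2,\frac2{\log(1+s)}\Big\}.
\]
We claim that $\varepsilon\Gamma\le C$. If $\tau\le9k/8$, then $(\tau-k)^+\le\tau/9$, and so $s\ge2\kappa e^{\tau/2}/\rho(\tau)\ge2\kappa e^{\tau/8}$. The claim then follows from the first bound in \eqref{Gamma}. If $\tau\ge9k/8$, then $\tau\ge k+1$, and the second bound gives $\Gamma\le Cke^{-k/8}\le C$.

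By the claim and \eqref{hess}, the matrix $\frac{s}{wG'(s)}B[u]$ has norm at most $C$. By \eqref{saddle}, it has an eigenvalue at least $\kappa$ and an eigenvalue at most $-\kappa$. Both Pucci inequalities therefore hold for $x\ne0$ with $\Lambda=4C/\kappa$. Since $F\in C^2$ and $u$ is smooth, they hold at the origin by continuity.
\end{proof}

\end{document}
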